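\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\H{\mathcal{H}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\def\sli{\mathcal{P}}
\def\Stab{\mathrm{Stab}}
\def\gen{\mathrm{gen}}
\def\lam{\lambda}
\def\eps{\varepsilon}
\def\endproof{\hfill{$\square$}\medskip}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Stability conditions associated to isolated singularities]
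{Stability conditions on Fukaya-Seidel categories of isolated singularities and period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected component of a space of Bridgeland stability conditions is a Stein manifold, and we use this to construct stability conditions from period maps. For an arbitrary isolated hypersurface singularity, in any dimension, the integrals $\int e^{-\lam F}\Omega$ with $\lam$ large define a locally biholomorphic map from the base of the universal unfolding to the space of stability conditions on the Fukaya-Seidel category. In the weighted homogeneous case the result is global: the integrals $\int e^{-f}dx$ are the central charges of a holomorphic family of stability conditions over the universal cover of the space of all polynomials $f$ with nondegenerate leading part.
\end{abstract}

\maketitle

\section{Introduction}
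Bridgeland \cite{Br1} attached to a triangulated category $\D$ a complex manifold $\Stab(\D)$ of stability conditions, on which the central charge is a local coordinate. When $\D$ comes from a singularity, one expects a map from the deformation space of the singularity to $\Stab(\D)$ under which central charges become period integrals.

Here we construct such a map for every isolated hypersurface singularity. The category is the Fukaya-Seidel category, and the periods are exponential periods. For weighted homogeneous singularities the map is defined for deformations of arbitrary size.

The constructions known in type $A_n$ rest on the trajectories of a quadratic differential on a curve. Our tool does not depend on the dimension. We show that the components of $\Stab(\D)$ are always Stein manifolds, so that holomorphic families of stability conditions obey the Hartogs extension theorem.

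\subsection{Background geometry}
Let $f$ be a holomorphic function of $n$ variables with an isolated critical point of Milnor number $\mu$. A generic deformation $F_s$ of $f$ has $\mu$ nondegenerate critical points. Their Lefschetz thimbles form a full exceptional collection in the Fukaya-Seidel category $\D$ of $f$ \cite{Se1,Se2,Se3}. On the other hand, K.~Saito's theory of primitive forms \cite{Sai} gives the base of the universal unfolding a Frobenius structure, whose deformed flat coordinates are expressed by the integrals
\begin{equation*}
\int_{\gamma}e^{-\lam F_s}\,\Omega
\end{equation*}
of a primitive form $\Omega$ over the thimbles $\gamma$. The expectation that these periods are central charges goes back to Takahashi \cite{Ta} and Bridgeland \cite{Br2}; see also \cite[Section 1.2]{IQ} and \cite{OT}.

For the $A_2$-singularity it was proved by Bridgeland-Qiu-Sutherland \cite{BQS}, and for all singularities of type $A$ by Haiden-Katzarkov-Kontsevich \cite{HKK}. The parallel statement for $N$-Calabi-Yau categories of type $A$ and twisted periods is due to Ikeda \cite{I}, after Thomas \cite{Th} and Bridgeland-Smith \cite{BS}. In these cases the period map identifies the deformation space, or its universal cover, with a component of the space of stability conditions.

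A weighted homogeneous polynomial itself should correspond to a stability condition of Gepner type \cite{KST,To}. On the mirror side, for categories of graded matrix factorizations, such points have recently been constructed in \cite{OAI,Wu,ALT}. Our concern is the period map on the whole deformation space, and we do not assume that a mirror exists.

\subsection{Summary of results}
We call a function \emph{generic} if it has $\mu$ critical values with pairwise distinct imaginary parts. The horizontal rays from these values then determine $\mu$ \emph{straight thimbles}, which are objects of $\D$ up to shift.

First let $f$ be any isolated singularity. Let $(F_s)_{s\in S}$ be a miniversal unfolding over a small ball $S\subset\C^{\mu}$, and let $\Omega$ be any holomorphic family of volume forms, for example one representing a primitive form. Integration of $e^{-\lam F_s}\Omega$ over thimbles ending in a fixed regular fiber gives a period map $\W_{\lam}\colon S\to\Hom(K(\D),\C)$.

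\begin{thm}[Theorem \ref{thm_local}]
\label{intro_local}
Let $S'\Subset S$ be a ball. For all sufficiently large $\lam>0$ there is a locally biholomorphic map $K_{\lam}$ making the diagram
\begin{equation*}
\xymatrix{
S' \ar[rr]^{K_{\lam}} \ar[dr]_{\W_{\lam}} && \Stab(\D) \ar[dl]^{\mathcal{Z}} \\
& \Hom(K(\D),\C) &
}
\end{equation*}
commute, where $\mathcal{Z}$ is the central charge map. If $F_s$ is generic, then for large $\lam$ the stable objects of $K_{\lam}(s)$ are exactly the straight thimbles.
\end{thm}

Next fix rational weights $0<q_i<1/2$ for the variables. Let $M$ be the space of polynomials $f=f_0+g$, where $f_0$ is weighted homogeneous of weight $1$ with an isolated critical point and $g$ is any sum of monomials of weight less than $1$. After squares are split off, every weighted homogeneous isolated singularity other than $A_1$ occurs as such an $f_0$. On the universal cover $\widetilde M$ we have the period map $\W(f)(\gamma)=\int_{\gamma}e^{-f}dx$.

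\begin{thm}[Theorem \ref{thm_global}]
\label{intro_global}
There is a $\pi_1(M)$-equivariant holomorphic map
\begin{equation*}
K\colon\widetilde M\longrightarrow\Stab(\D)
\end{equation*}
with $\mathcal{Z}\circ K=\W$.
\end{thm}

No parameter is assumed large or small here. At a weighted homogeneous polynomial, $K(f_0)$ is of Gepner type for the monodromy functor (Corollary \ref{cor_gepner}). If all weights equal $1/d$, then $M$ consists of the polynomials of degree $d$ whose top part defines a smooth projective hypersurface, and $\D$ is the derived category of the $n$-th tensor power of the $A_{d-1}$-quiver \cite{FU}.

Both theorems depend on the following general result. As usual, stability conditions are required to have the support property.

\begin{thm}[Theorem \ref{thm_stein}]
\label{intro_stein}
For any triangulated category $\D$, every connected component of $\Stab(\D)$ is a Stein manifold.
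\end{thm}

\subsection{Basic ideas}
We never classify the stable objects of a general $F_s$. Instead we construct the lift of the period map where this is easy, and extend it by complex analysis.

Suppose that the critical values are distinct and $\lam$ is large. Then any two thimbles have very different masses or very different phases. We order the thimbles accordingly and glue a t-structure along the resulting filtration of $\D$. Its simple objects differ from thimbles by a bounded number of much lighter thimbles, so the periods give a stability condition (Proposition \ref{prop_wall}). Stability conditions of this kind are familiar from \cite{Ma,CP} and from the noncommutative minimal model program \cite{HL,HLR,KRZ}.

At a general point of the bifurcation set, either critical values coincide or an $A_2$-singularity appears. The second case is modeled on the Airy function, as in \cite{BQS}. Once one point on each component of the bifurcation set has been treated, Theorem \ref{intro_stein} and the Hartogs theorem give all remaining points, including the original singularity.

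Theorem \ref{intro_stein} holds because the logarithm of the best constant in the support property is plurisubharmonic. This is reminiscent of Gendron's application of the maximum principle to shortest saddle connections \cite{Ge}.

\subsection{Remaining problems}
We do not determine the images of $K_{\lam}$ and $K$, nor their global injectivity properties. We also do not show that stable objects have special Lagrangian representatives. Finally, our results concern exponential periods, which correspond to $N=\infty$ in \cite{BQS}. The analogue of Theorem \ref{intro_global} for $N$-Calabi-Yau categories and twisted periods is not proved here.

\subsection*{Notations}
We write $\Hom^k(E,E')=\Hom(E,E'[k])$ and $\Hom^{\bullet}=\bigoplus_k\Hom^k$. The triangulated subcategory generated by objects $E_1,\dots,E_r$ is $\langle E_1,\dots,E_r\rangle$. A domain is a nonempty connected open set. The parameter $\lam$ is always real and positive.

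\section{Unfoldings and exponential periods}
The standard facts used in this section can be found in \cite{AGV} and \cite{Ph}.

\subsection{Two families of functions}
We consider a holomorphic family $(F_s)_{s\in S}$ of functions of $x=(x_1,\dots,x_n)$ over a simply connected complex manifold $S$. It comes with a form $\Omega=P(x,s)\,dx_1\wedge\dots\wedge dx_n$, where $P$ is holomorphic and nowhere zero. Two cases are treated in parallel.

\smallskip
\emph{The local case.} Let $f\colon(\C^n,0)\to(\C,0)$ have an isolated critical point of Milnor number $\mu$, and let $F$ be a miniversal unfolding. Choose a Milnor ball $B$, then a small $\eta>0$, and then a ball $S\subset\C^{\mu}$ so small that for all $s\in S$:
\begin{itemize}
\item the fibers of $F_s$ over $|u|\le2\eta$ are transverse to $\partial B$;
\item the critical values of $F_s$ on $B$ lie in $|u|<\eta/4$;
\item the functions $\partial F/\partial s_k$ form a basis of the Jacobian algebra of $F_s$ on $B$.
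\end{itemize}
The form $\Omega$ is arbitrary. We put $B_s=B\cap\{|F_s|\le2\eta\}$ and
\begin{equation*}
\Gamma_s=H_n(B_s,\,B_s\cap F_s^{-1}(\eta);\Z).
\end{equation*}

\emph{The global case.} Give $x_i$ a rational weight $0<q_i<1/2$ and put $|q|=\sum q_i$. Let $M_0$ be the space of weighted homogeneous polynomials of weight $1$ with an isolated critical point, which we assume to be nonempty. Let $L$ be the span of the monomials of weight less than $1$. We put $M=M_0\times L$ and $S=\widetilde M=\widetilde{M_0}\times L$. The function $F_s$ is the polynomial underlying $s$, and $P=1$. It has $\mu=\prod(q_i^{-1}-1)$ critical points, counted with multiplicity. We put
\begin{equation*}
\Gamma_s=H_n(\C^n,\,\{\Re F_s\gg0\};\Z).
\end{equation*}

In both cases the groups $\Gamma_s$ form a local system of lattices of rank $\mu$, so they are identified with a single lattice $\Gamma$. The periods
\begin{equation*}
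Z_{s,\lam}(\gamma)=\int_{\gamma}e^{-\lam F_s}\,\Omega\qquad(\gamma\in\Gamma)
\end{equation*}
define a holomorphic map $\W_{\lam}\colon S\to\Hom(\Gamma,\C)$, $s\mapsto Z_{s,\lam}$.

\subsection{Bifurcation sets}
The bifurcation set $\Sigma\subset S$ consists of those $s$ for which $F_s$ has fewer than $\mu$ distinct critical values. Let $S^{\gen}\subset S\setminus\Sigma$ be the open set where the $\mu$ critical values have distinct imaginary parts.

\begin{defi}
A point $s_*\in\Sigma$ is \emph{ordinary} if $\Sigma$ is smooth at $s_*$, every critical point of $F_{s_*}$ has type $A_1$ or $A_2$, and distinct critical values of $F_{s_*}$ have distinct imaginary parts.
\end{defi}

\begin{lem}
\label{lem_bif}
The set $\Sigma$ is empty or an analytic hypersurface, and $S^{\gen}$ is dense in $S$. Every irreducible component of $\Sigma$ contains an ordinary point.
\end{lem}
{\bf Proof.}
The set $\Sigma$ is the zero set of the discriminant of the characteristic polynomial of $F_s$ acting on its Jacobian algebra. It is not all of $S$, since a generic linear perturbation of $F_s$ is a Morse function with distinct critical values.

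We claim that the functions with a critical point of type other than $A_1$, $A_2$ have codimension at least two. For a versal unfolding this is well known. In the global case consider
\begin{equation*}
I=\{(f,x,[v])\in M\times\C^n\times\mathbb{P}^{n-1}\mid df(x)=0,\ \Hess f(x)\,v=0\}.
\end{equation*}
Since $q_i<1/2$, the space $L$ contains all polynomials of degree at most two. Hence $I$ is Zariski open in a vector bundle over $\C^n\times\mathbb{P}^{n-1}$, and it is irreducible of dimension $\dim M-1$. Every $f\in M$ has degree at least three, and adding quadratic polynomials does not change its third derivative. So the equation $D^3f(x)(v,v,v)=0$ defines a proper closed subset of $I$. At a critical point of type other than $A_1$, $A_2$, some nonzero $v$ in the kernel of the Hessian satisfies this equation. This proves the claim.

It remains to separate the imaginary parts of distinct critical values by a small motion preserving $\Sigma$. In the global case we multiply $F_s$ by a complex number close to $1$. In the local case $S$ is, near any $s$, the product of the miniversal bases of the critical points of $F_s$. We add small constants to these germs, using the same constant for germs with the same critical value. These motions give both the density of $S^{\gen}$ and the ordinary points.
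\endproof

Let $p$ be an $A_2$-point of $F_{s_*}$, where $s_*$ is ordinary. The family $F$ is a versal unfolding of this germ. Hence there are coordinates $w$ near $p$, depending on $s$, in which
\begin{equation}
\label{eq_normal}
F_s=b(s)+a(s)w_1-\tfrac13w_1^3+w_2^2+\dots+w_n^2,
\qquad a(s_*)=0,\quad da(s_*)\ne0.
\end{equation}
In particular $\Sigma=\{a=0\}$ near $s_*$.

\subsection{Graded vanishing paths}
Let $s\notin\Sigma$. By a \emph{vanishing path} we mean a smooth path $c$ in $\C$ which starts horizontally at a critical value $u$, avoids the other critical values, and runs to the right as a graph over the real axis. In the local case it stays in the disk of radius $2\eta$ and ends at $\eta$. In the global case it is eventually a horizontal ray.

A \emph{system} consists of $\mu$ vanishing paths which are disjoint, except at $\eta$ in the local case. For $s\in S^{\gen}$ we have the system of \emph{straight} paths. These are the horizontal rays; in the local case they turn toward $\eta$ when the real part reaches $\eta/2$.

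Let $p$ be the critical point over $u$. A \emph{grading} of $c$ is a real number $\alpha$ such that, for one of the two square roots,
\begin{equation*}
A:=\frac{(2\pi)^{n/2}P(p,s)}{\sqrt{\det\Hess F_s(p)}}\in\R_{>0}\,e^{i\pi\alpha}.
\end{equation*}
The square root orients the Lefschetz thimble over $c$, which therefore has a class $[c,\alpha]\in\Gamma$. Laplace's method gives
\begin{equation}
\label{eq_laplace}
Z_{s,\lam}([c,\alpha])=\lam^{-n/2}e^{-\lam u}\,\bigl(A+o(1)\bigr)\qquad(\lam\to\infty),
\end{equation}
locally uniformly when $(s,c,\alpha)$ varies continuously. In the global case the tail of the path causes no difficulty: by weighted scaling, the integral of $dx/dF_s$ over the vanishing cycle grows at most polynomially along $c$. We call
\begin{equation*}
\varphi=\alpha-\frac{\lam}{\pi}\Im u
\end{equation*}
the \emph{expected phase} of $(c,\alpha)$.

\section{Fukaya-Seidel categories}
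\subsection{Thimbles as exceptional objects}
The following statement collects all that we need from symplectic geometry.

\begin{prop}[\cite{Se1,Se2}, {\cite[Sections 16--18]{Se3}}, \cite{GPS}]
\label{prop_thimble}
There are a $\C$-linear triangulated category $\D$ with finite dimensional $\Hom^{\bullet}$ spaces, an isomorphism $K(\D)\cong\Gamma$, and an object $\Delta(c,\alpha)\in\D$ for each $s\notin\Sigma$ and each graded vanishing path, with the following properties.
\begin{itemize}
\item[(T1)] The isomorphism class of $\Delta(c,\alpha)$ is constant under continuous deformations of $(s,c,\alpha)$. Its class in $\Gamma$ is $[c,\alpha]$, and $\Delta(c,\alpha+1)\cong\Delta(c,\alpha)[1]$.
\item[(T2)] A graded system, numbered from top to bottom at the ends of the paths, gives a full exceptional collection $(\Delta_1,\dots,\Delta_{\mu})$. Thus $\Hom^{\bullet}(\Delta_i,\Delta_j)=0$ for $i>j$.
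\item[(T3)] Let $c_i$ and $c_j$ be neighbors in a system, and let $c_i'$ be obtained by pushing $c_i$ across the starting point of $c_j$. Then $\Delta(c_i',\alpha_i)$ is the mutation of $\Delta_i$ through $\Delta_j$, normalized to be isomorphic to $\Delta_i$ in $\D/\langle\Delta_j\rangle$.
\item[(T4)] For $i<j$, the space $\Hom^{\bullet}(\Delta_i,\Delta_j)$ is the Floer cohomology of the two vanishing cycles. It is zero if they are disjoint, and one dimensional if they meet transversely in one point.
\item[(T5)] In the global case, each $g\in\pi_1(M)$ gives an autoequivalence $T_g$ which sends the object of a graded path at $s$ to the object of the same graded path at $g\cdot s$.
\end{itemize}
\end{prop}

Here $\D$ is the Fukaya-Seidel category, generated by the thimbles as graded Lagrangian branes, and $\alpha$ is the value of the grading at the critical point. The category depends only on the total space together with the reference fiber, and it is invariant under deformations of this pair. It therefore forms a local system over the whole of $S$, including $\Sigma$. This local system is trivial because $S$ is simply connected.

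In our convention the shift raises the grading, and morphisms go from upper paths to lower paths. The other usual convention gives the opposite category.

\subsection{Hearts from exceptional collections}
Let $(\Delta_1,\dots,\Delta_r)$ be a full exceptional collection in a triangulated category with finite dimensional $\Hom^{\bullet}$ spaces, and put $\F_i=\langle\Delta_1,\dots,\Delta_i\rangle$. Let $\nabla_i\in\F_i$ be the object which satisfies $\Hom^{\bullet}(\F_{i-1},\nabla_i)=0$ and is isomorphic to $\Delta_i$ in $\F_i/\F_{i-1}$.

For $\nu\in\Z^r$, we say that the heart of a bounded t-structure is \emph{$\nu$-adapted} if it has finite length and its simple objects can be listed as $L_1,\dots,L_r$ with
\begin{equation*}
L_i\in\F_i,\qquad L_i\cong\Delta_i[\nu_i]\ \text{ in }\F_i/\F_{i-1}.
\end{equation*}
In that case $\F_j=\langle L_1,\dots,L_j\rangle$. So the cohomology objects of an object of $\F_j$ have composition factors among $L_1,\dots,L_j$.

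\begin{prop}[{\cite[Section 1.4]{BBD}}, {\cite[Propositions 1 and 2]{Be}}]
For every $\nu\in\Z^r$ there is a bounded t-structure such that $\D^{\le0}(\nu)$ is the extension closure of the objects $\Delta_i[k]$ with $k\ge\nu_i$, and $\D^{\ge0}(\nu)$ is that of the objects $\nabla_i[k]$ with $k\le\nu_i$. Its heart $\H(\nu)$ is $\nu$-adapted.
\end{prop}

\begin{lem}
\label{lem_heart}
\begin{itemize}
\item[(1)] $\H(\nu)$ is the only $\nu$-adapted heart.
\item[(2)] There is a constant $C$, independent of $\nu$, such that the simple object $L_i$ of $\H(\nu)$ is an iterated extension of one copy of $\Delta_i[\nu_i]$ and at most $C$ objects
\begin{equation*}
\Delta_j[k]\quad\text{with}\quad j<i,\quad\nu_j\le k\le\nu_i+C.
\end{equation*}
\end{itemize}
\end{lem}
{\bf Proof.}
(1) Let $\H'$ be $\nu$-adapted, with simple objects $L_i'$. Let $d$ be the top degree in which $\Delta_j[\nu_j]$ has cohomology with respect to $\H'$. There is a nonzero map $\Delta_j[\nu_j]\to L_l'[-d]$ with $l\le j$. Since $\Hom^{\bullet}(\Delta_j,\F_{j-1})=0$, we must have $l=j$ and $d=0$. Dually, $\nabla_j[\nu_j]$ has no cohomology in negative degrees. Thus both halves of the t-structure of $\H(\nu)$ are contained in those of $\H'$, and the t-structures coincide.

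(2) The exceptional collection gives maps
\begin{equation*}
0=Y_i\to Y_{i-1}\to\dots\to Y_0=L_i
\end{equation*}
such that the cone $G_j$ of $Y_j\to Y_{j-1}$ is a direct sum of shifts of $\Delta_j$, and $G_i=\Delta_i[\nu_i]$. Taking the $j$-th component is an exact functor and $L_i\in\D^{\le0}(\nu)$. So every summand $\Delta_j[k]$ of $G_j$ has $k\ge\nu_j$.

Let $j<i$ and $k\ge\nu_j$. A map $\Delta_j[k]\to L_i$ factors through $H^0(\Delta_j[k])$, whose composition factors are among $L_1,\dots,L_j$. It is therefore zero. The cone of $Y_{j-1}\to L_i$ lies in $\F_{j-1}$, so $\Hom(\Delta_j[k],Y_{j-1})=0$ as well. We obtain an injection
\begin{equation*}
\Hom(\Delta_j[k],G_j)\hookrightarrow\Hom(\Delta_j[k],Y_j[1]).
\end{equation*}
Now $Y_j$ is an iterated extension of $G_{j+1},\dots,G_i$. By descending induction on $j$, the number of summands $\Delta_j[k]$ of $G_j$ and the integers $|k-\nu_i|$ are bounded in terms of the graded spaces $\Hom^{\bullet}(\Delta_l,\Delta_{l'})$ alone.
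\endproof

\section{Bridgeland stability conditions}
\subsection{Spaces of stability conditions}
In this section $\D$ is any nonzero triangulated category with a surjection $v\colon K(\D)\to\Lambda$ onto a lattice of finite rank. For Fukaya-Seidel categories we take $\Lambda=K(\D)$. Fix a Euclidean norm on $\Lambda_{\R}$ for which nonzero lattice vectors have length at least $1$. Give $V=\Hom(\Lambda,\C)$ the dual Hermitian norm.

A stability condition $\sigma=(Z,\sli)$ consists of $Z\in V$ and a slicing $\sli$ of $\D$, such that $Z(E)\in\R_{>0}e^{i\pi\phi}$ for every nonzero $E\in\sli(\phi)$ \cite{Br1}. We require the support property \cite{KS}, which says that
\begin{equation*}
\psi(\sigma):=\sup\Bigl\{\log\frac{|v(E)|}{|Z(E)|}\Bigm| E\text{ is $\sigma$-semistable}\Bigr\}
\end{equation*}
is finite. Every nonzero object $E$ then has a finite filtration by stable objects refining its Harder-Narasimhan filtration. The sum of the numbers $|Z|$ over the factors is the mass $m_{\sigma}(E)$. Their largest and smallest phases are $\phi^{\pm}_{\sigma}(E)$. We use the following facts.
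\begin{itemize}
\item[(S1)] The topology of $\Stab(\D)$ is defined by a generalized metric, for which all functions $\phi^{\pm}_{\sigma}(E)$ and $\log m_{\sigma}(E)$ are $1$-Lipschitz \cite[Proposition 8.1]{Br1}.
\item[(S2)] The map $\mathcal{Z}\colon\Stab(\D)\to V$ is a local isomorphism. It has a section through $\sigma$ over the open ball with center $Z$ and radius $e^{-\psi(\sigma)}$. This is \cite[Theorem 1.2]{Ba} for the quadratic form $e^{2\psi(\sigma)}|Z(\gamma)|^2-|\gamma|^2$, which is nonnegative on semistable classes and negative definite on the kernel of every element of that ball.
\item[(S3)] The set of $\sigma$ for which a given object is stable is open \cite[Section 7]{BS}.
\item[(S4)] Let $\H$ be a heart of finite length with finitely many simple objects, and let $\theta\in\R$. If $Z$ gives all simple objects phases in $(\theta,\theta+1)$, there is a unique stability condition $(Z,\sli)$ with $\sli((\theta,\theta+1])=\H$. It depends continuously on $Z$ \cite[Proposition 5.3]{Br1}, \cite[Lemma 5.2]{Br2}.
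\end{itemize}
The group $\C$ acts by $t\cdot(Z,\sli)=(e^{-i\pi t}Z,\sli(\,\cdot+\Re t))$.

A \emph{lift} of a map to $V$ means a continuous lift through $\mathcal{Z}$. A lift of a holomorphic map is holomorphic. Two lifts on a connected space coincide as soon as they agree at one point.

\begin{lem}
\label{lem_equal}
Let $(Z,\sli)$ and $(Z,\sli')$ be stability conditions with the same central charge. Suppose that $\theta<\theta'<\theta+1$ and
\begin{equation*}
\sli(>\theta+1)\subset\sli'(>\theta')\subset\sli(>\theta).
\end{equation*}
Then $\sli=\sli'$.
\end{lem}
{\bf Proof.}
The heart $\H'=\sli'((\theta',\theta'+1])$ is the tilt of $\H=\sli((\theta,\theta+1])$ at the torsion pair $(\H\cap\H',\,\H\cap\H'[-1])$. The central charge of a nonzero torsion object has phase in $(\theta',\theta+1]$. That of a nonzero torsion-free object has phase in $(\theta,\theta']$. The first class is closed under quotients and the second under subobjects, so they are contained in $\sli((\theta',\theta+1])$ and $\sli((\theta,\theta'])$ respectively. Hence $\H'\subset\sli((\theta',\theta'+1])$, and these two hearts are equal.
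\endproof

\subsection{Plurisubharmonic functions}
We use one criterion twice. Let $h$ be a continuous function. Suppose that near each point there is a pluriharmonic function which is at most $h$ and equals $h$ at that point. Then $h$ satisfies the sub-mean value inequality on small disks, so it is plurisubharmonic.

\begin{lem}
\label{lem_phase}
For every nonzero object $E$, the functions $\phi^+_{\sigma}(E)$ and $-\phi^-_{\sigma}(E)$ are plurisubharmonic on $\Stab(\D)$.
\end{lem}
{\bf Proof.}
Given $\sigma_0$, choose a stable object $E'$ of phase $\phi^+_{\sigma_0}(E)$ with a nonzero map to $E$. By (S3) it remains stable near $\sigma_0$. Its phase is pluriharmonic there and is at most $\phi^+_{\sigma}(E)$. The second statement is dual.
\endproof

\begin{prop}
\label{prop_psh}
The function $\psi$ is continuous and plurisubharmonic on $\Stab(\D)$.
\end{prop}
{\bf Proof.}
The supremum defining $\psi$ need not be attained, so we penalize objects of large mass. For $\eps\ge0$ put
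\begin{equation*}
\psi_{\eps}(\sigma)=\sup_{E\ne0}\ \log\frac{|v(E)|}{m_{\sigma}(E)^{1+\eps}}.
\end{equation*}
If $E$ has stable factors $E_j$, then
\begin{equation*}
|v(E)|\le\sum_j|v(E_j)|,\qquad m_{\sigma}(E)^{1+\eps}\ge\sum_jm_{\sigma}(E_j)^{1+\eps}.
\end{equation*}
So the supremum may be taken over stable objects only. In particular $\psi_0=\psi$. Also $\psi_{\eps}\le(1+\eps)\psi$, because $|v(E)|\ge1$ for stable $E$. By (S1) every $\psi_{\eps}$ is continuous.

Let $\eps>0$ and fix $\sigma_0$. For a stable object the ratio above is at most $e^{\psi(\sigma_0)}m_{\sigma_0}(E)^{-\eps}$. The stable objects of bounded mass have only finitely many classes in $\Lambda$. Hence the supremum is attained at some $\sigma_0$-stable object $E$. By (S3), near $\sigma_0$ we have
\begin{equation*}
\psi_{\eps}(\sigma)\ge\log|v(E)|-(1+\eps)\log|Z(E)|,
\end{equation*}
with equality at $\sigma_0$. The right side is pluriharmonic, so $\psi_{\eps}$ is plurisubharmonic.

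Clearly $\liminf_{\eps\to0}\psi_{\eps}\ge\psi$. Therefore $\psi=\sup_{\eps>0}\psi_{\eps}/(1+\eps)$. A continuous supremum of plurisubharmonic functions is plurisubharmonic.
\endproof

\subsection{The Stein property}
Let $\overline{\mathbb D}\subset\C$ be the closed unit disk.

\begin{lem}
\label{lem_cont}
Let $Y$ be a compact metric space. Let $h\colon[0,1]\times\overline{\mathbb D}\times Y\to V$ be continuous, and holomorphic in the second variable on the open disk. Then every lift of $h$ on
\begin{equation*}
(\{0\}\times\overline{\mathbb D}\times Y)\cup([0,1]\times\partial\mathbb D\times Y)
\end{equation*}
extends to a lift on the whole space.
\end{lem}
{\bf Proof.}
By compactness, $\psi\le C$ on the image of the given lift for some $C$. Suppose that the lift has been extended over $[0,r]$. By Proposition \ref{prop_psh} and the maximum principle, $\psi\le C$ on the image of the extension. By (S2) and the uniform continuity of $h$, it extends over $[0,r+\delta]\cap[0,1]$, where $\delta>0$ does not depend on $r$. By uniqueness of lifts, the new extension agrees with the given lift over $\partial\mathbb D$. Finitely many steps complete the proof.
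\endproof

\begin{thm}
\label{thm_stein}
Every connected component $X$ of $\Stab(\D)$ is a Stein manifold.
\end{thm}
{\bf Proof.}
The map $\mathcal{Z}$ makes $X$ an unramified Riemann domain over $V$. Let $R(\sigma)$ be the radius of the largest ball about $\mathcal{Z}(\sigma)$ over which there is a section through $\sigma$. If $R$ is infinite somewhere, then $X\cong V$. Otherwise, by Oka's theorem \cite{Oka}, it suffices to show that $-\log R$ is plurisubharmonic.

Let $\sigma_t$ be a holomorphic family in $X$, defined near $\overline{\mathbb D}$. Let $g$ be a polynomial with $|e^{g(t)}|<R(\sigma_t)$ for $|t|=1$. Apply Lemma \ref{lem_cont}, with $Y$ the closed unit ball of $V$, to
\begin{equation*}
h(r,t,y)=\mathcal{Z}(\sigma_t)+re^{g(t)}y.
\end{equation*}
It shows that $|e^{g(t)}|\le R(\sigma_t)$ for $|t|\le1$. Thus $-\log R(\sigma_t)$ is subharmonic.
\endproof

\begin{cor}
\label{cor_hartogs}
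Let $U\subset U'$ be domains in a complex manifold such that every holomorphic function on $U$ extends to $U'$. If $h\colon U'\to V$ is holomorphic, then every lift of $h$ on $U$ extends to a lift on $U'$.
\end{cor}
{\bf Proof.}
The lift takes values in one component of $\Stab(\D)$. This component embeds in some $\C^k$ as the common zero set of a family of entire functions. Extend the $k$ coordinates to $U'$ and use the identity theorem.
\endproof

\subsection{The $A_2$-quiver and the Airy function}
We need one explicit lift. It is a form of the case $N=\infty$ of \cite{BQS}. We include a proof because the exact phases will matter.

List the indecomposable objects of $D^b(A_2)$ as $X_j$ $(j\in\Z)$, so that $X_{j+3}=X_j[1]$ and there are exact triangles $X_j\to X_{j+1}\to X_{j+2}\to X_{j+3}$. For any masses and any phases $\phi<\phi'$, there is a unique stability condition in which $X_j$ and $X_{j+1}$ are stable with these masses and phases. It depends continuously on them. If $\phi'-\phi<1$, then all indecomposable objects are stable. If $\phi'-\phi>1$, then only the shifts of $X_j$ and $X_{j+1}$ are stable \cite{BQS}.

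Put $\omega=e^{2\pi i/3}$ and
\begin{equation*}
y_j(z)=e^{i\pi j/3}\Ai(\omega^{2j}z).
\end{equation*}
Then $y_{j+3}=-y_j$ and $y_j-y_{j+1}+y_{j+2}=0$, so $X_j\mapsto y_j(z)$ is a central charge. The zeros of $\Ai$ are negative real numbers, so $y_1$ and $y_2$ have no zeros in the closed sector $T=\{|\arg(-z)|\le\pi/3\}$. Normalize their logarithms by $\Im\log y_j(0)=\pi j/3$. The classical asymptotics of $\Ai$ \cite[Chapter 11]{Ol} give, for $\xi=-z$ and $z\to\infty$ in $T$,
\begin{equation}
\label{eq_airy}
\begin{aligned}
\log y_1&=-\tfrac23i\xi^{3/2}-\tfrac14\log\xi+\tfrac14\pi i-\log(2\sqrt{\pi})+o(1),\\
\log y_2&=+\tfrac23i\xi^{3/2}-\tfrac14\log\xi+\tfrac34\pi i-\log(2\sqrt{\pi})+o(1).
\end{aligned}
\end{equation}

\begin{lem}
\label{lem_airy}
The central charges $X_j\mapsto y_j(z)$ have a lift $\tau\colon\C\to\Stab(D^b(A_2))$ such that, for $z\in T$ and $j=1,2$, the object $X_j$ is stable of phase $\pi^{-1}\Im\log y_j(z)$.
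\end{lem}
{\bf Proof.}
Consider the harmonic function $\delta=\pi^{-1}\Im(\log y_2-\log y_1)$ on $T$. On the two boundary rays, $y_2/y_1$ equals
\begin{equation*}
\frac{2\Ai(|z|)}{\Ai(|z|)-i\Bi(|z|)}\quad\text{and}\quad\frac{\Ai(|z|)+i\Bi(|z|)}{2\Ai(|z|)}.
\end{equation*}
Both lie in the open first quadrant. Since $\delta(0)=1/3$, we have $\delta>0$ on $\partial T$. By \eqref{eq_airy}, $\delta\ge1/2+o(1)$ at infinity. Hence $\delta>0$ on $T$, and this defines $\tau$ on $T$.

Since $y_{j+1}(z)=e^{i\pi/3}y_j(\omega^2z)$, the pairs $(X_2,X_3)$ and $(X_3,X_4)$ give lifts on the two rotated sectors in the same way. At $z=0$ all three lifts give each $X_j$ the phase $j/3$. So they agree on the common rays.
\endproof

\section{From periods to stability conditions}
We return to the family $F$ and its Fukaya-Seidel category $\D$.

\subsection{Standard stability conditions}
\begin{defi}
Let $s\in S^{\gen}$. A stability condition is \emph{standard at $(s,\lam)$} if
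\begin{itemize}
\item its central charge is $Z_{s,\lam}$;
\item its stable objects are exactly the objects $\Delta(c,\alpha)$ with $c$ straight;
\item the phase of each of them differs from the expected phase by less than $1/2$.
\end{itemize}
\end{defi}
These conditions determine all stable objects and their phases. So at most one stability condition is standard at $(s,\lam)$.

\begin{defi}
A \emph{standard family} on an open set $U\subset S$ consists of lifts $K_{\lam}\colon U\to\Stab(\D)$ of $\W_{\lam}$, given for all large $\lam$, with the following property. For every compact $Y\subset U\cap S^{\gen}$ and all $\lam$ larger than a bound depending on $Y$, the stability condition $K_{\lam}(s)$ is standard at $(s,\lam)$ for all $s\in Y$. A point of $S$ is \emph{good} if some neighborhood of it carries a standard family.
\end{defi}
Our aim is to show that every point is good.

\begin{lem}
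\label{lem_patch}
Every open set which is relatively compact in the set of good points carries a standard family.
\end{lem}
{\bf Proof.}
On a domain, two standard families agree for large $\lam$, because they agree at a generic point. Cover the closure of the given set by finitely many open sets $U_k'\Subset U_k$, where $U_k$ carries a standard family. Each $U_k'\cap U_l'$ meets only finitely many components of $U_k\cap U_l$. So for large $\lam$ the lifts on the sets $U_k'$ fit together.
\endproof

\subsection{Wall crossing}
We first cross the walls where critical values have equal imaginary parts. Any number of them may be aligned at the same time.

\begin{prop}
\label{prop_wall}
Every point $s_*\in S\setminus\Sigma$ is good. Moreover, let $u_1,\dots,u_{\mu}$ be the critical values of $F_s$. For each nonzero $E\in\D$ there is a constant $C_E$ such that, for $s$ near $s_*$ and large $\lam$, the phases of $E$ in $K_{\lam}(s)$ satisfy
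\begin{equation}
\label{eq_bound}
-\frac{\lam}{\pi}\max_i\Im u_i-C_E\le\phi^-(E)\le\phi^+(E)\le-\frac{\lam}{\pi}\min_i\Im u_i+C_E.
\end{equation}
\end{prop}
{\bf Proof.}
\emph{Step 1: a reference system.}
Group the critical values of $F_{s_*}$ into rows according to their imaginary parts. Number them row by row from top to bottom, and within each row from right to left. Enclose the rows in disjoint thin horizontal strips.

Choose a system $c_1,\dots,c_{\mu}$ running in these strips, in which $c_i$ passes below the values $u_j$ of its own row with $j<i$. Choose gradings $\alpha_i$, and extend these data continuously over a small ball $U$ about $s_*$. By (T1) and (T2) we obtain a full exceptional collection $(\Delta_1,\dots,\Delta_{\mu})$ which does not depend on $s\in U$. After shrinking $U$, there is $\rho>0$ such that for $j<i$ and $s\in U$
\begin{equation}
\label{eq_rows}
\begin{cases}
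\Re u_j>\Re u_i+\rho&\text{if $i$ and $j$ are in the same row},\\
\Im u_j>\Im u_i+\rho&\text{otherwise}.
\end{cases}
\end{equation}

\emph{Step 2: construction of the lift.}
Let $\varphi_i$ be the expected phase of $(c_i,\alpha_i)$ at $(s,\lam)$. Call $\theta\in\R$ \emph{admissible} if its distance from each set $\varphi_i+\Z$ exceeds $1/(3\mu)$. Admissible numbers always exist. Given one, define $\nu\in\Z^{\mu}$ by
\begin{equation*}
\theta<\varphi_i+\nu_i<\theta+1,
\end{equation*}
and let $L_1,\dots,L_{\mu}$ be the simple objects of $\H(\nu)$.

Consider the description of $L_i$ in Lemma \ref{lem_heart}(2). If $j$ is in a higher row than $i$, then $\nu_j>\nu_i+C$ for large $\lam$ by \eqref{eq_rows}. So no shift of $\Delta_j$ occurs in $L_i$. If $j<i$ is in the same row, then $Z_{s,\lam}(\Delta_j)/Z_{s,\lam}(\Delta_i)=O(e^{-\lam\rho})$ by \eqref{eq_laplace}, and at most $C$ such factors occur. Hence
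\begin{equation}
\label{eq_simple}
Z_{s,\lam}(L_i)=Z_{s,\lam}(\Delta_i[\nu_i])\,\bigl(1+O(e^{-\lam\rho})\bigr),
\end{equation}
uniformly in $s$ and $\theta$. This number has phase $\varphi_i+\nu_i+o(1)$, which lies in $(\theta,\theta+1)$ for large $\lam$. By (S4) there is a stability condition $K_{\lam}(s)=(Z_{s,\lam},\sli)$ with $\sli((\theta,\theta+1])=\H(\nu)$.

It is unchanged if we add an integer to $\theta$. If $\theta<\theta'<\theta+1$ are both admissible, then $\nu_i\le\nu_i'\le\nu_i+1$ for all $i$, and so
\begin{equation*}
\D^{\le0}(\nu)[1]\subset\D^{\le0}(\nu')\subset\D^{\le0}(\nu).
\end{equation*}
By Lemma \ref{lem_equal}, $K_{\lam}(s)$ is independent of $\theta$. For fixed $\lam$ we can use the same $\theta$ and $\nu$ at all points near $s$. So $K_{\lam}$ is continuous by (S4).

\emph{Step 3: the family is standard.}
Let $s\in U\cap S^{\gen}$, and let $E_i$ be the object of the straight path from $u_i$ with grading $\alpha_i$. Within one strip the critical values have distinct real parts. A system of paths in the strip is therefore determined up to isotopy by the vertical order of their ends, and every order occurs. Exchanging neighbors $c_i$ and $c_j$ with $j<i$ pushes $c_i$ across $u_j$. By (T3) this changes neither the subcategories $\F_l$ nor the image of any $\Delta_l$ in $\F_l/\F_{l-1}$. Consequently
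\begin{equation*}
E_i\in\F_i,\qquad E_i\cong\Delta_i\ \text{ in }\F_i/\F_{i-1}.
\end{equation*}

If $\Im u_i<\Im u_j$, then $\Hom^{\bullet}(E_i,E_j)=0$ by (T2). If $\Im u_i>\Im u_j$, then $\nu_i-\nu_j\to+\infty$ as $\lam\to\infty$. So for large $\lam$, locally uniformly in $s\in U\cap S^{\gen}$,
\begin{equation*}
\Hom^k(E_i[\nu_i],E_j[\nu_j])=0\qquad(i\ne j,\ k\le1).
\end{equation*}
The objects $E_i[\nu_i]$ are thus the simple objects of a semisimple heart \cite[Lemma 3.14]{Ma}. This heart is $\nu$-adapted, so it equals $\H(\nu)$ by Lemma \ref{lem_heart}(1). Hence the stable objects are the shifts of the $E_i$. By \eqref{eq_simple}, $E_i$ has phase $\varphi_i+o(1)$. This shows that $s_*$ is good.

Finally, $\Delta_i[\nu_i]\in\sli(>\theta)$ and $\nabla_i[\nu_i]\in\sli(\le\theta+1)$. So $\phi^-(\Delta_i)>\varphi_i-1$ and $\phi^+(\nabla_i)<\varphi_i+1$. A fixed object $E$ is an iterated extension of shifts of the $\Delta_i$, and also of shifts of the $\nabla_i$. This gives \eqref{eq_bound}.
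\endproof

\begin{cor}
\label{cor_one}
Let $K_{\lam}$ be lifts of $\W_{\lam}$ on a domain $U$, given for all large $\lam$. Suppose that for one point $s\in U\cap S^{\gen}$, the stability condition $K_{\lam}(s)$ is standard for all large $\lam$. Then $(K_{\lam})$ is a standard family.
\end{cor}
{\bf Proof.}
The set $U\setminus\Sigma$ is connected. So $s$ and any compact subset of $U\cap S^{\gen}$ lie in a domain $U'\Subset U\setminus\Sigma$. By Proposition \ref{prop_wall} and Lemma \ref{lem_patch}, $U'$ carries a standard family. For large $\lam$ it agrees with $K_{\lam}$ at $s$, hence on $U'$.
\endproof

\begin{rem}
\label{rem_param}
These arguments use only (T1)--(T3), the density of $S^{\gen}$, and formula \eqref{eq_laplace} with $A\ne0$. They apply equally to a subcategory generated by the thimbles of some of the critical points, if these thimbles satisfy (T1)--(T3) in that subcategory. They also apply to central charges depending continuously on a further parameter $r\in[0,1]$, provided that \eqref{eq_laplace} holds uniformly in $r$. The gradings are then continued along with the argument of $A$, and the resulting lifts are continuous in $(r,s)$.
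\end{rem}

\subsection{Ordinary points of the bifurcation set}
\begin{prop}
\label{prop_ordinary}
Every ordinary point $s_*\in\Sigma$ is good.
\end{prop}
{\bf Proof.}
Choose coordinates $(t,s')$ centered at $s_*$ with $\Sigma=\{t=0\}$. Let $Q$ be a small closed polydisk about $s_*$, and let $\partial_tQ\subset Q$ be the part where $|t|$ is maximal. We work in a slightly larger open polydisk $U$. For a critical point $p$ of $F_{s_*}$ write $u_p=F_{s_*}(p)$. Choose $\rho>0$ such that distinct values $u_p$ have imaginary parts at least $4\rho$ apart. We may assume that for $s\in U$ the critical points of $F_s$ near $p$ have values within $\rho$ of $u_p$.

\emph{Step 1: decomposition into blocks.}
For $s\in U\setminus\Sigma$ take a system whose paths stay close to the straight paths from the values $u_p$. Let $\D_p$ be generated by the thimbles of the critical points near $p$.

If $p\ne p'$ and $u_p=u_{p'}$, the vanishing cycles belonging to $p$ and $p'$ lie, in a nearby fiber, in disjoint balls about these points. So $\D_p$ and $\D_{p'}$ are completely orthogonal by (T4). Any two such systems are related by deformations and by moves (T3) among paths belonging to the same value $u_p$. It follows that $\D_p$ depends neither on $s$ nor on the system.

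By (T2), the subcategories $\D_p$ form a semiorthogonal decomposition of $\D$, and for $p\ne p'$
\begin{equation}
\label{eq_blocks}
\Hom^{\bullet}(\D_p,\D_{p'})\ne0\quad\Longrightarrow\quad\Im u_p\ge\Im u_{p'}+4\rho.
\end{equation}
If $p$ has type $A_1$, then $\D_p$ is generated by one exceptional object. If $p$ has type $A_2$, then its two vanishing cycles meet transversely once, and $\D_p\cong D^b(A_2)$ by (T4).

By Remark \ref{rem_param}, the restriction of $Z_{s,\lam}$ to $K(\D_p)$ has a standard family of lifts to $\Stab(\D_p)$ on each domain which is relatively compact in $U\setminus\Sigma$. We claim that for large $\lam$ these lifts extend from $\partial_tQ$ to $Q$. If $p$ has type $A_1$, this is clear, because \eqref{eq_laplace} holds for its thimble uniformly on $Q$. In Steps 2 and 3 we assume that $p$ has type $A_2$.

\emph{Step 2: the model central charge.}
Use the normal form \eqref{eq_normal}. Let $\Omega^0$ be the constant multiple of $dw_1\wedge\dots\wedge dw_n$ which agrees with $\Omega$ at $(p,s_*)$. Identify the thimbles generating $\D_p$ with those of the polynomial on the right of \eqref{eq_normal}. Let $Z^0_{s,\lam}$ be the exponential period of this polynomial and $\Omega^0$, taken over complete thimbles. The value of $Z^0_{s,\lam}$ on a thimble has the form
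\begin{equation*}
\pm\kappa\,y_j(\lam^{2/3}a(s)),\qquad\kappa=\text{const}\cdot\lam^{-(n-1)/2-1/3}e^{-\lam b(s)}.
\end{equation*}

For $r\in[0,1]$ put $Z^r=(1-r)Z^0+rZ$ on $K(\D_p)$. These central charges satisfy \eqref{eq_laplace} with $\Omega$ replaced by $(1-r)\Omega^0+r\Omega$. If $U$ is small, this form does not vanish at the critical points near $p$. By Remark \ref{rem_param}, the $Z^r$ have standard families of lifts away from $\Sigma$, continuous in $r$. We now compute this family for $r=0$, using gradings with respect to $\Omega^0$.

Take a generic point $s$ near $s_*$ at which $a(s)$ is close to the negative real axis. The two critical values $b\pm\frac23a^{3/2}$ lie nearly one above the other. Let $X_1$ and $X_2$ be the upper and the lower straight thimble, with gradings $\alpha_1$ and $\alpha_2$ chosen so that $\Hom(X_1,X_2)\ne0$. This labels the indecomposable objects of $\D_p$ as in Lemma \ref{lem_airy}.

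Move $a$ once clockwise around $0$. The two critical values make three half turns, and in each of them the lower value passes to the left of the upper one. By (T3), the pair consisting of the upper and the lower straight thimble changes as follows:
\begin{equation*}
(X_1,X_2)\to(X_3,X_1)\to(X_2,X_3)\to(X_4,X_2).
\end{equation*}
At the end the two critical points have been exchanged. Their Hessian determinants in the coordinates $w$ are opposite throughout, so both gradings have changed by the same amount $\beta$. Since $X_4=X_1[1]$, we obtain $\alpha_1+\beta=\alpha_2$ and $\alpha_2+\beta=\alpha_1+1$. Therefore
\begin{equation}
\label{eq_half}
\alpha_2-\alpha_1=\tfrac12.
\end{equation}

Compare \eqref{eq_laplace} with \eqref{eq_airy}, where $z=\lam^{2/3}a(s)$. The exponential factors show that $Z^0(X_1)=\kappa y_1$ and $Z^0(X_2)=\pm\kappa y_2$, for a suitable sign of $\kappa$. By \eqref{eq_half} the second sign is $+$. Choose a holomorphic branch of $\log\kappa$ and apply the $\C$-action to $\tau(\lam^{2/3}a(s))$. This gives a lift of $Z^0$ on all of $U$.

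We choose the branch so that, at our point $s$, the phase of $X_1$ is the expected one up to $o(1)$. By \eqref{eq_airy} and \eqref{eq_half}, the same then holds for $X_2$. The difference of the two phases tends to $+\infty$, so their shifts are the only stable objects. The lift is thus standard at $s$ for large $\lam$. It therefore agrees on $\partial_tQ$ with the standard family for $r=0$.

\emph{Step 3: the true central charge.}
For large $\lam$ we have now lifted $Z^r$ on $(\{0\}\times Q)\cup([0,1]\times\partial_tQ)$. By Lemma \ref{lem_cont} the lift extends to $[0,1]\times Q$. Its restriction to $r=1$ proves the claim of Step 1. For every $p$, we denote the resulting stability conditions on $\D_p$ by $(Z_{s,\lam},\sli_p)$, where $s\in Q$.

\emph{Step 4: gluing the blocks.}
Let $E\in\D_p$ be nonzero. By \eqref{eq_bound} for $\D_p$, there is a constant $C_E$ such that for large $\lam$
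\begin{equation*}
\Bigl|\phi^{\pm}(E)+\frac{\lam}{\pi}\Im u_p\Bigr|\le\frac{\lam\rho}{\pi}+C_E
\end{equation*}
on $\partial_tQ$. By Lemma \ref{lem_phase} and the maximum principle, the same bound holds on $Q$. Each $\D_p$ has finitely many indecomposable objects up to shift. Together with \eqref{eq_blocks}, this shows that for large $\lam$ and all $s\in Q$
\begin{equation}
\label{eq_glue}
\Hom(\sli_p(\phi),\sli_{p'}(\phi'))=0\qquad(p\ne p',\ \phi'\le\phi+1).
\end{equation}

Put $\sli(\phi)=\bigoplus_p\sli_p(\phi)$. By \eqref{eq_glue} there are no morphisms from higher to lower phases. Every object of $\D$ has a filtration by objects of the blocks, which we refine by their Harder-Narasimhan filtrations. Suppose that two consecutive factors belong to different blocks, and that the phase of the subobject is at most that of the quotient. Then their extension splits by \eqref{eq_glue}. So the factors can be sorted by phase, and $\sli$ is a slicing.

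Thus $K_{\lam}(s)=(Z_{s,\lam},\sli)$ is a stability condition, whose stable objects are those of the blocks. The support property and continuity in $s$ are inherited from the blocks. At a generic point it is standard for large $\lam$, because this is true in each block. Corollary \ref{cor_one} completes the proof.
\endproof

\subsection{Extension over the bifurcation set}
\begin{prop}
\label{prop_good}
Every point of $S$ is good.
\end{prop}
{\bf Proof.}
Let $U\subset U'\subset S$ be domains such that holomorphic functions extend from $U$ to $U'$. Suppose that $U$ is relatively compact in the set of good points. Then all points of $U'$ are good, by Lemma \ref{lem_patch}, Corollary \ref{cor_hartogs} and Corollary \ref{cor_one}. We apply this to Hartogs figures.

Near a smooth point of $\Sigma$ choose a polydisk with coordinates $(t,s')$ in which $\Sigma=\{t=0\}$. By Proposition \ref{prop_wall}, all points with $t\ne0$ are good. Suppose that one point $(0,s_0')$ is good. Then the good set also contains all points with $s'$ near $s_0'$. So it contains the closures of Hartogs figures whose hulls exhaust the polydisk, and every point of the polydisk is good.

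It follows that the good points form an open and closed subset of the smooth locus of $\Sigma$. By Lemma \ref{lem_bif} and Proposition \ref{prop_ordinary}, this subset meets every connected component. Hence all points outside the singular locus $\Sigma_1$ of $\Sigma$ are good.

The analytic set $\Sigma_1$ has codimension at least two in $S$. Each of its smooth points lies in the hull of a Hartogs figure whose closure avoids $\Sigma_1$, and is therefore good. We repeat this argument with the singular locus of $\Sigma_1$, and conclude by induction on the dimension.
\endproof

\subsection{Construction of the maps}
\begin{thm}
\label{thm_local}
In the local case, every ball $S'\Subset S$ carries a standard family $K_{\lam}\colon S'\to\Stab(\D)$ of lifts of $\W_{\lam}$. For large $\lam$ the map $K_{\lam}$ is locally biholomorphic.
\end{thm}
{\bf Proof.}
The family exists by Proposition \ref{prop_good} and Lemma \ref{lem_patch}. It remains to show that the Jacobian of $\W_{\lam}$ has no zeros on $S'$. Fix a basis $\gamma_1,\dots,\gamma_{\mu}$ of $\Gamma$. The sum of the critical values, counted with multiplicity, is holomorphic on $S$. Hence so is
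\begin{equation*}
J_{\lam}=\lam^{\mu n/2-\mu}\,e^{\lam(u_1+\dots+u_{\mu})}\det\Bigl(\frac{\partial Z_{s,\lam}(\gamma_j)}{\partial s_k}\Bigr).
\end{equation*}
The thimbles of a system form a basis of $\Gamma$. By \eqref{eq_laplace} and the Cauchy estimates, $J_{\lam}$ converges locally uniformly on $S\setminus\Sigma$ to $\pm\det(A_i\,\partial u_i/\partial s_k)$. By the maximum principle it converges locally uniformly on $S$ to a holomorphic function $J$.

Let $p_i$ be the critical points. Since $\partial u_i/\partial s_k=(\partial F/\partial s_k)(p_i)$, on $S\setminus\Sigma$ we have
\begin{equation*}
J^2=(2\pi)^{\mu n}\det\Bigl(\sum_{i=1}^{\mu}\frac{P^2\,\partial_{s_k}F\,\partial_{s_l}F}{\det\Hess F_s}(p_i)\Bigr)_{k,l}.
\end{equation*}
This is, up to the constant, the determinant of the Grothendieck residue pairing in the basis $P\,\partial_{s_k}F$ of the Jacobian algebra. That pairing depends holomorphically on $s$ and is nondegenerate for every $s\in S$. So $J$ has no zeros, and for large $\lam$ the function $J_{\lam}$ has none on the closure of $S'$.
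\endproof

In the global case we remove the parameter $\lam$ by scaling. The group $\R_{>0}$ acts on $M$ by
\begin{equation*}
(\lam\cdot f)(x)=\lam f(\lam^{-q_1}x_1,\dots,\lam^{-q_n}x_n).
\end{equation*}
This action multiplies a monomial of weight $w$ by $\lam^{1-w}$. It is trivial on $M_0$ and lifts to $\widetilde M$. Put $\W=\W_1$.

\begin{thm}
\label{thm_global}
In the global case there is a unique holomorphic map $K\colon\widetilde M\to\Stab(\D)$ such that
\begin{itemize}
\item[(1)] $\mathcal{Z}\circ K=\W$;
\item[(2)] for every $s\in S^{\gen}$ and all large $\lam$, the stability condition $K(\lam\cdot s)$ is standard at $(\lam\cdot s,1)$.
\end{itemize}
It satisfies $K(g\cdot s)=T_g(K(s))$ for all $g\in\pi_1(M)$.
\end{thm}
{\bf Proof.}
A change of variables gives $Z_{\lam\cdot s,1}=\lam^{|q|}Z_{s,\lam}$. The action multiplies critical values by $\lam$ and preserves gradings. By (T1), $s$ and $\lam\cdot s$ have the same straight thimbles. So a stability condition is standard at $(s,\lam)$ if and only if it becomes standard at $(\lam\cdot s,1)$ when its central charge is multiplied by $\lam^{|q|}$.

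Let $U_0\Subset\widetilde{M_0}$ be a domain. Let $U$ be the product of $U_0$ with the unit polydisk of $L$ in monomial coordinates. The domains $\lam\cdot U$ increase with $\lam$ and exhaust $U_0\times L$. By Proposition \ref{prop_good} and Lemma \ref{lem_patch}, $U$ carries a standard family. After rescaling, it gives lifts $K^{\lam}$ of $\W$ on $\lam\cdot U$ for all large $\lam$.

Choose a point $s\in U\cap S^{\gen}$ and a compact neighborhood $Y\subset U\cap S^{\gen}$ of it. For all $\lam$ beyond some bound, $K^{\lam}$ is standard on $\lam\cdot Y$. If $\lam'/\lam$ is close to $1$, then $\lam\cdot s\in\lam'\cdot Y$. So $K^{\lam}$ and $K^{\lam'}$ agree at $\lam\cdot s$, and hence on the smaller of their two domains. The maps $K^{\lam}$ therefore define a lift of $\W$ on $U_0\times L$. It satisfies (2), because every orbit in $U_0\times L$ meets $U$.

Property (2) determines a lift on each connected set of the form $U_0\times L$. So the lifts for different $U_0$ agree on overlaps, and $K$ exists and is unique. By (T5), the map $s\mapsto T_g^{-1}(K(g\cdot s))$ also satisfies (1) and (2). It is therefore equal to $K$.
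\endproof

\subsection{Monodromy and Gepner points}
Let $s\in\widetilde{M_0}\times\{0\}$ lie over a weighted homogeneous polynomial $f_0$. Let $T_0$ be the monodromy autoequivalence of the loop $e^{2\pi i\theta}f_0$, $0\le\theta\le1$, lifted from $s$.

\begin{cor}
\label{cor_gepner}
The stability condition $K(s)=(Z,\sli)$ satisfies $T_0(K(s))=(2|q|)\cdot K(s)$. In particular
\begin{equation*}
T_0(\sli(\phi))=\sli(\phi+2|q|)\qquad\text{for all }\phi\in\R,
\end{equation*}
so that $K(s)$ is of Gepner type in the sense of \cite{To}.
\end{cor}
{\bf Proof.}
We have $e^{2\pi i\theta}f_0(x)=f_0(e^{2\pi i\theta q_1}x_1,\dots,e^{2\pi i\theta q_n}x_n)$. So along the loop the central charge is $e^{-2\pi i\theta|q|}Z$. Both $K$ and $\theta\mapsto(2\theta|q|)\cdot K(s)$ lift this path, and they agree at $\theta=0$. Comparing them at $\theta=1$ and using the equivariance of $K$ gives the result.
\endproof

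\begin{thebibliography}{BBD82}

\bibitem[ALT]{ALT}
A.~Aravena, P.~Liu and J.~Tevelev.
\newblock Gepner stability conditions on hypersurface categories.
\newblock arXiv:2611.05350.

\bibitem[AGV]{AGV}
V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko.
\newblock {\em Singularities of differentiable maps, I and II}.
\newblock Birkh\"auser, Boston, 1985 and 1988.

\bibitem[Bay19]{Ba}
A.~Bayer.
\newblock A short proof of the deformation property of Bridgeland stability conditions.
\newblock {\em Math. Ann.}, 375:1597--1613, 2019.

\bibitem[BBD82]{BBD}
A.~A. Be{\u\i}linson, J.~Bernstein and P.~Deligne.
\newblock Faisceaux pervers.
\newblock {\em Ast\'erisque}, 100:5--171, 1982.

\bibitem[Bez03]{Be}
R.~Bezrukavnikov.
\newblock Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone.
\newblock {\em Represent. Theory}, 7:1--18, 2003.

\bibitem[Bri07]{Br1}
T.~Bridgeland.
\newblock Stability conditions on triangulated categories.
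\newblock {\em Ann. of Math.}, 166:317--345, 2007.

\bibitem[Bri09]{Br2}
T.~Bridgeland.
\newblock Spaces of stability conditions.
\newblock In {\em Algebraic geometry, Seattle 2005}, Proc. Sympos. Pure Math. 80, pages 1--21. Amer. Math. Soc., 2009.

\bibitem[BQS]{BQS}
T.~Bridgeland, Y.~Qiu and T.~Sutherland.
\newblock Stability conditions and the $A_2$ quiver.
\newblock arXiv:1406.2566.

\bibitem[BS15]{BS}
T.~Bridgeland and I.~Smith.
\newblock Quadratic differentials as stability conditions.
\newblock {\em Publ. Math. IH\'ES}, 121:155--278, 2015.

\bibitem[CP10]{CP}
J.~Collins and A.~Polishchuk.
\newblock Gluing stability conditions.
\newblock {\em Adv. Theor. Math. Phys.}, 14:563--607, 2010.

\bibitem[FU]{FU}
M.~Futaki and K.~Ueda.
\newblock Homological mirror symmetry for Brieskorn-Pham singularities.
\newblock arXiv:0912.0316.

\bibitem[GPS24]{GPS}
S.~Ganatra, J.~Pardon and V.~Shende.
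\newblock Sectorial descent for wrapped Fukaya categories.
\newblock {\em J. Amer. Math. Soc.}, 37:499--635, 2024.

\bibitem[Gen20]{Ge}
Q.~Gendron.
\newblock Les strates ne poss\`edent pas de vari\'et\'es compl\`etes.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 358:197--200, 2020.

\bibitem[HKK17]{HKK}
F.~Haiden, L.~Katzarkov and M.~Kontsevich.
\newblock Flat surfaces and stability structures.
\newblock {\em Publ. Math. IH\'ES}, 126:247--318, 2017.

\bibitem[HL]{HL}
D.~Halpern-Leistner.
\newblock The noncommutative minimal model program.
\newblock arXiv:2301.13168.

\bibitem[HLR]{HLR}
D.~Halpern-Leistner and A.-A. Robotis.
\newblock The space of augmented stability conditions.
\newblock arXiv:2501.00710.

\bibitem[Ike]{I}
A.~Ikeda.
\newblock Stability conditions on $\mathrm{CY}_N$ categories associated to $A_n$-quivers and period maps.
\newblock arXiv:1405.5492.

\bibitem[IQ]{IQ}
A.~Ikeda and Y.~Qiu.
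\newblock $q$-Stability conditions on Calabi-Yau-$\mathbb{X}$ categories.
\newblock arXiv:1807.00469.

\bibitem[KST07]{KST}
H.~Kajiura, K.~Saito and A.~Takahashi.
\newblock Matrix factorizations and representations of quivers II: type ADE case.
\newblock {\em Adv. Math.}, 211:327--362, 2007.

\bibitem[KRZ]{KRZ}
T.~Karube, A.-A. Robotis and V.~Zuliani.
\newblock Toward the noncommutative minimal model program for Fano varieties.
\newblock arXiv:2601.20739.

\bibitem[KS]{KS}
M.~Kontsevich and Y.~Soibelman.
\newblock Stability structures, motivic Donaldson-Thomas invariants and cluster transformations.
\newblock arXiv:0811.2435.

\bibitem[Mac07]{Ma}
E.~Macr\`i.
\newblock Stability conditions on curves.
\newblock {\em Math. Res. Lett.}, 14:657--672, 2007.

\bibitem[Oka53]{Oka}
K.~Oka.
\newblock Sur les fonctions analytiques de plusieurs variables IX. Domaines finis sans point critique int\'erieur.
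\newblock {\em Japan. J. Math.}, 23:97--155, 1953.

\bibitem[Olv74]{Ol}
F.~W.~J. Olver.
\newblock {\em Asymptotics and special functions}.
\newblock Academic Press, New York, 1974.

\bibitem[Ope]{OAI}
OpenAI.
\newblock A Gepner stability condition on every smooth quintic threefold.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem[OT]{OT}
T.~Otani and A.~Takahashi.
\newblock Gamma integral structure for an invertible polynomial of chain type.
\newblock arXiv:2101.11373.

\bibitem[Pha85]{Ph}
F.~Pham.
\newblock La descente des cols par les onglets de Lefschetz, avec vues sur Gauss-Manin.
\newblock {\em Ast\'erisque}, 130:11--47, 1985.

\bibitem[Sai83]{Sai}
K.~Saito.
\newblock Period mapping associated to a primitive form.
\newblock {\em Publ. RIMS}, 19:1231--1264, 1983.

\bibitem[Sei01a]{Se1}
P.~Seidel.
\newblock Vanishing cycles and mutation.
\newblock In {\em European Congress of Mathematics, Vol. II}, pages 65--85. Birkh\"auser, 2001.

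\bibitem[Sei01b]{Se2}
P.~Seidel.
\newblock More about vanishing cycles and mutation.
\newblock In {\em Symplectic geometry and mirror symmetry}, pages 429--465. World Scientific, 2001.

\bibitem[Sei08]{Se3}
P.~Seidel.
\newblock {\em Fukaya categories and Picard-Lefschetz theory}.
\newblock European Mathematical Society, Z\"urich, 2008.

\bibitem[Tak]{Ta}
A.~Takahashi.
\newblock Matrix factorizations and representations of quivers I.
\newblock arXiv:math/0506347.

\bibitem[Tho06]{Th}
R.~P. Thomas.
\newblock Stability conditions and the braid group.
\newblock {\em Comm. Anal. Geom.}, 14:135--161, 2006.

\bibitem[Tod]{To}
Y.~Toda.
\newblock Gepner type stability conditions on graded matrix factorizations.
\newblock arXiv:1302.6293.

\bibitem[Wu]{Wu}
D.~Wu.
\newblock Construction of stability conditions on some Kuznetsov components.
\newblock arXiv:2611.02388.

\end{thebibliography}
\end{document}
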